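\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{{\bf T}}
\newcommand{\Tbar}{\overline{\bf T}}
\newcommand{\C}{\mathcal C}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Def}{def}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Weil-Petersson Geodesics with Prescribed Ends]
{Weil-Petersson Geodesics with Prescribed Ending Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Daskalopoulos and Wentworth proved that every pseudo-Anosov mapping class has
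a Weil-Petersson axis. We show that no symmetry is needed: any two distinct
minimal filling laminations are the ending laminations of a complete
Weil-Petersson geodesic in Teichm\"uller space. The geodesic is unique for all
pairs exactly when Teichm\"uller space has complex dimension at most three. The
main step is to prove that Weil-Petersson geodesics do not backtrack in the
curve graph of any nonannular subsurface. We deduce that large subsurface
projections force short curves, and that a ray which pinches no curve has a
filling ending lamination. Both statements were conjectured by Brock, Masur
and Minsky.
\end{abstract}

\maketitle

\section{Introduction}

In the hyperbolic plane, the axis of a hyperbolic isometry is one instance of a
more basic fact: any two points at infinity are joined by a geodesic. For the
Weil-Petersson metric on Teichm\"uller space, axes were constructed by
Daskalopoulos and Wentworth \cite[Theorem 1.1]{DW}, who proved that a
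pseudo-Anosov mapping class preserves a unique complete geodesic (see also
\cite{W2,Y}). The more basic fact is harder to reach. The metric is incomplete,
its curvature is not bounded away from zero, and its completion contains flats
and is not locally compact. Without a group element there is also no compact
quotient in which to take limits. Our purpose is to prove it nevertheless.

Let $S$ be an oriented surface of genus $g$ with $n$ punctures and complexity
$\xi(S)=3g-3+n\geq1$. We write $\T$ for its Teichm\"uller space with the
Weil-Petersson distance $d$, and $\Tbar$ for the completion. The curve graph
$\C(S)$ is hyperbolic \cite{MM1}, and its boundary is the space $\EL$ of
minimal filling laminations \cite{Kl}. Assigning to each surface one of its
curves of bounded length turns a path in $\Tbar$ into a coarse path in $\C(S)$,
called its {\bf shadow}. A geodesic $u:\R\to\T$ {\bf joins} $\nu^-$ to $\nu^+$
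if its shadow converges to $\nu^\pm\in\EL$ as $t\to\pm\infty$. By \cite{Kl},
$\nu^\pm$ are then the ending laminations of $u$ in the sense of Brock, Masur
and Minsky \cite{BMM1}.

\begin{Thm}\label{T:main}
Any two distinct laminations $\nu^-,\nu^+\in\EL$ are joined by a complete
Weil-Petersson geodesic in $\T$. If $\xi(S)\leq3$, this geodesic is always
unique. If $\xi(S)\geq4$, there are pairs for which it is not unique.
\end{Thm}

\noindent The theorem of \cite{DW} is recovered by taking the two laminations
fixed by a pseudo-Anosov (Corollary \ref{C:axis}).

Existence was previously known under restrictions on the ends or on the
surface. Brock, Masur and Minsky treated rays that recur to the thick part
\cite[Theorem 1.3]{BMM1} and laminations with bounded combinatorics
\cite{BMM2}. Modami \cite{Mo1,Mo2} developed the theory for \emph{narrow} end
invariants, a condition which keeps geodesics away from the flats. Other
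criteria for visibility are due to Hamenst\"adt \cite{H} and to Minsky and
Modami \cite{MiMo}. For $\xi(S)\leq3$, Brock and Masur \cite{BrM} described the
boundary at infinity using relative hyperbolicity, and our uniqueness statement
in that range is close to their work. Examples of distinct rays with the same
filling ending lamination are attributed to Brock in the introduction to
\cite{BMM1}. We have not seen his construction and claim no priority for this
phenomenon; we give a proof that covers every surface with $\xi(S)\geq4$.

The main new ingredient is the following. We write $d_Y$ for the distance
between projections to the curve graph of a subsurface $Y$ (see Section
\ref{S:proj}).

\begin{Thm}\label{T:back}
There is a constant $B=B(S)$ such that for every geodesic $u$ in $\Tbar$, every
nonannular subsurface $Y\subseteq S$, and all times $a\leq b\leq c$,
$$
d_Y(u(a),u(b))+d_Y(u(b),u(c))\leq d_Y(u(a),u(c))+2B\ .
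$$
\end{Thm}

\noindent In particular, shadows are unparametrized quasigeodesics with uniform
constants. For Teichm\"uller geodesics this is due to Masur and Minsky
\cite{MM1} when $Y=S$ and to Rafi \cite{R2} in general. Their proofs use the
flat structure defined by a quadratic differential, which is not available
here.

Here is the idea of the proof. We measure the total backtracking of a segment
by a number $\delta$, defined using coarse medians. By induction on the
complexity, a segment near a boundary stratum backtracks by no more than a
multiple of its distance from the stratum. Since that distance is convex, a
segment with backtracking $\delta$ must contain about $\delta$ disjoint
subsegments, each with backtracking a definite fraction of $\delta$. Iteration
gives more such subsegments than any power of $\delta$. On the other hand, we
find a piece of the segment which still backtracks by a multiple of $\delta$,
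and which is covered by polynomially many intervals on which little
backtracking is possible. These two facts are incompatible for large $\delta$.

To take limits of geodesics we must also control twisting. This is done by the
next result, in which annuli are allowed.

\begin{Thm}\label{T:short}
For every $\varepsilon>0$ there is a constant $K(\varepsilon)$, depending only
on $\varepsilon$ and $S$, with the following property. Let $Y$ be a proper
subsurface and $\alpha$ a component of $\partial Y$. If $u$ is a geodesic in
$\T$ along which $\ell_\alpha\geq\varepsilon$, then the projection of $u$ to
$\C(Y)$ has diameter at most $K(\varepsilon)$.
\end{Thm}

\noindent This is the analogue of a theorem of Rafi \cite{R1}. It gives part (2)
of the Short Curves Conjecture \cite[Conjecture 1.8]{BMM1} (Corollary
\ref{C:kleinian}), whose combinatorial form is
\cite[Conjecture 1.3(1)]{Mo1}. Special cases appear in \cite{BMM2,Mo1,MiMo}.
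The converse implication is false \cite{MiMo}. We also obtain
\cite[Conjecture 1.9]{BMM1}, which was proved there for recurrent rays:

\begin{Thm}\label{T:rays}
Let $r:[0,\infty)\to\T$ be a geodesic ray. Either the length of some curve
tends to zero along $r$, or the shadow of $r$ converges to a point of $\EL$.
\end{Thm}

Sections \ref{S:wp} and \ref{S:proj} collect the known results that we use.
Throughout, $C$ and $c$ denote positive constants which may change from line to
line. Unless stated otherwise they depend only on $S$ and on the parameters
displayed.


\section{The Weil-Petersson Metric}\label{S:wp}

Curves are essential, nonperipheral and simple, and are taken up to isotopy.
Geodesic segments and rays have unit speed unless stated otherwise. For a
multicurve $\sigma$, let $D(\sigma)\subset\Tbar$ be the set where all curves of
$\sigma$ have length zero, and put
$$
h_\sigma(x)=d(x,D(\sigma))\ .
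$$

\begin{Prop}[\cite{Ma,DW,W2,Y}]\label{P:completion}
\par\noindent
\begin{enumerate}
\item $\T$ has negative curvature, and $\Tbar$ is a complete CAT(0) space. It
is the augmented Teichm\"uller space. Its topology is given by Fenchel-Nielsen
coordinates, in which the twist about a curve of length zero is forgotten.
\item $D(\sigma)$ is closed and convex. It is isometric to the product of the
spaces $\Tbar(W)$, over the components $W$ of $S\setminus\sigma$.
\item At an interior point of a geodesic segment in $\Tbar$, the curves of
length zero are exactly those of length zero at both endpoints.
\end{enumerate}
\end{Prop}

Thus $h_\sigma$ is convex along geodesics, as is the distance between two
constant speed geodesics. By (3), a ray issuing from a point of $\T$ stays in
$\T$. By (1) and the flat strip theorem \cite{BH}, two complete geodesics in
$\T$ at bounded distance coincide.

For $x\in\T$ and a curve $\alpha$, define a function on the universal cover of
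$x$ by
$$
\mathbb P_\alpha(p)=\sum_{\tilde\alpha}e^{-2\,{\rm dist}(p,\tilde\alpha)}\ ,
$$
summing over the lifts of the geodesic $\alpha$. It descends to $x$.

\begin{Prop}[{Wolpert \cite{W1}, \cite[\S1.2]{W3}}]\label{P:wolpert}
The function $\ell_\alpha$ is convex on $\T$, and its gradient is bounded by
$C(L)$ where $\ell_\alpha\leq L$. For a tangent vector represented by a harmonic
Beltrami differential $\mu$,
$$
d\ell_\alpha(\mu)^2\leq 2\ell_\alpha\Hess\ell_\alpha(\mu,\mu)\ ,\qquad
C^{-1}\!\int_x|\mu|^2\,\mathbb P_\alpha\,dA\leq\Hess\ell_\alpha(\mu,\mu)
\leq C\!\int_x|\mu|^2\,\mathbb P_\alpha\,dA\ .
$$
\end{Prop}

\begin{Lem}\label{L:hessian}
Suppose that $\beta$ crosses $\alpha$, that $\ell_\alpha(x)\geq\varepsilon$,
and that $\ell_\beta(x)\leq L$. Then
$(d\ell_\beta)^2\leq C(\varepsilon,L)\Hess\ell_\alpha$ at $x$.
\end{Lem}

\begin{proof}
It suffices to show that $\mathbb P_\beta\leq C(\varepsilon,L)\mathbb P_\alpha$.
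Let $Q$ be the set of lifts of one intersection point of $\alpha$ and $\beta$.
The lifts of $\beta$ are disjoint, and each contains points of $Q$ spaced at
most $L$ apart. Hence
$\mathbb P_\beta(p)\leq e^{2L}\sum_{q\in Q}e^{-2\,{\rm dist}(p,q)}$. Each
$q\in Q$ also lies on a lift $\tilde\alpha$, along which the points of $Q$ are
spaced at least $\varepsilon$ apart. If $s$ is the distance from $q$ to the foot
of $p$ on $\tilde\alpha$, then
${\rm dist}(p,q)\geq{\rm dist}(p,\tilde\alpha)+s-\log4$. Now sum the geometric
series along each $\tilde\alpha$.
\end{proof}

For each $x\in\Tbar$, fix a pants decomposition $P(x)$ which contains the nodes
of $x$ and whose lengths are at most the Bers constant \cite{Bu}. We need the
following standard fact.
\begin{equation}\label{E:crossing}
\text{If $x\in\T$ and $\ell_\alpha(x)\geq\varepsilon$, some curve crossing
$\alpha$ has length at most $\Lambda(\varepsilon)$.}
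\end{equation}
If $\alpha\notin P(x)$, a curve of $P(x)$ will do. If $\alpha\in P(x)$, take a
curve dual to $\alpha$ in the Fenchel-Nielsen chart of $P(x)$, and apply to it
the power of the Dehn twist about $\alpha$ given by the number of full turns in
the twist coordinate.


\section{Subsurface Projections}\label{S:proj}

A {\bf domain} is a connected essential subsurface of complexity at least one;
$S$ itself is a domain. A {\bf subsurface} is a domain or an annulus about a
curve. We write $\partial Y$ for the multicurve formed by the nonperipheral
boundary components of $Y$, or the core in the case of an annulus, and we put
$h_Y=h_{\partial Y}$. A multicurve {\bf cuts} $Y$ if it cannot be isotoped off
$Y$. Two subsurfaces {\bf overlap} if each is cut by the boundary of the other.
If $\partial Y$ cuts a domain $U$, then either $Y\subsetneq U$ or $Y$ and $U$
overlap.

We use the curve graphs $\C(Y)$ and the projections of \cite{MM2}. If $\sigma$
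cuts $Y$, let $\pi_Y(\sigma)$ be one vertex of its projection. For a domain $Y$
and $x\in\Tbar$, put $\pi_Y(x)=\pi_Y(P(x))$. For an annulus with core $\alpha$
and $x\in\T$, we project instead a shortest curve crossing $\alpha$. Distances
between projections are denoted $d_Y$, or $d_\alpha$ for an annulus, and Gromov
products by
$$
(x|y)^Y_z=\tfrac12\bigl(d_Y(x,z)+d_Y(z,y)-d_Y(x,y)\bigr)\ .
$$
Theorem \ref{T:back} asserts that $(u(a)|u(c))^Y_{u(b)}\leq B$. Finally,
$[t]_K$ equals $t$ if $t\geq K$, and equals $0$ otherwise.

\begin{Prop}\label{P:tools}
There are constants $K_0>M\geq1$, depending only on $S$, such that the
following hold. Points lie in $\Tbar$, or in $\T$ if an annulus is involved.
\begin{enumerate}
\item[(P1)] {\rm\cite{MM1}} Each $\C(Y)$ is hyperbolic, and
$(x|y)_z\geq\min\{(x|w)_z,(w|y)_z\}-M$ for any four vertices.
\item[(P2)] {\rm\cite{MM2,Br}} For a domain $Y$, we have $d_Y(x,y)\leq M$ if
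$d(x,y)\leq1$, and $d_Y(x,\sigma)\leq M$ if $x\in D(\sigma)$ and $\sigma$ cuts
$Y$. For any subsurface $Y$, we have $d_Y(x,\beta)\leq C(L)$ if $\beta$ cuts $Y$
and $\ell_\beta(x)\leq L$.
\item[(P3)] {\rm\cite{Be}} If $Y$ and $Z$ overlap, then
$\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}\leq M$.
\item[(P4)] {\rm\cite{MM2}} If $Y\subsetneq Z$ and $d_Y(x,y)>M$, then every
geodesic from $\pi_Z(x)$ to $\pi_Z(y)$ passes within $M$ of
$\pi_Z(\partial Y)$. If $Y$ is a domain, some vertex of the geodesic does not
cut $Y$.
\item[(P5)] {\rm\cite{MM2,Br}} For each $K\geq K_0$, the distance $d(x,y)$
agrees with $\sum_Y[d_Y(x,y)]_K$ up to multiplicative and additive constants
$C(K)$. The sum is over domains.
\item[(P6)] {\rm\cite{BM2}} Any three points have a {\bf median}
$w=\med(x,y,z)\in\Tbar$. For all domains $Y$ it satisfies
$|d_Y(z,w)-(x|y)^Y_z|\leq M$, and likewise with $x,y,z$ permuted. In particular
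$(x|y)^Y_w\leq M$.
\item[(P7)] {\rm\cite{BM1,Br}} If $d_U(x,\sigma)\leq K$ for every domain $U$
cut by $\sigma$, then $h_\sigma(x)\leq C(K)$.
\item[(P8)] {\rm\cite{BBF}} The domains can be colored with finitely many
colors so that distinct domains of the same color overlap. The domain $S$ has a
color of its own.
\item[(P9)] {\rm\cite{MM2}} For fixed $o,x\in\T$, $d_Y(o,x)$ is bounded over
all subsurfaces $Y$. For fixed $o$ and $K$, only finitely many pants
decompositions $P$ satisfy $d_Y(o,P)\leq K$ for every subsurface $Y$ that they
cut.
\end{enumerate}
\end{Prop}

\noindent Statements (P6), (P7) and (P9) are usually made for markings; our
versions follow by extending pants decompositions to markings.

We will often use the following intermediate value principle, which comes from
(P2). If $Y$ is a domain and $F$ is a $1$-Lipschitz function on $\C(Y)$, then
$F(\pi_Y(u(t)))$ changes by at most $M$ in unit time along a geodesic $u$. So it
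meets every closed interval of length $M$ lying between two of its values.

The next two lemmas are variants of familiar arguments from \cite{MM2,Be}.

\begin{Lem}\label{L:count}
Let $x,y\in\Tbar$ and $\Theta\geq1$. There are at most $(2\Theta+3)^{\xi(S)}$
domains $U$ such that $d_U(x,y)>M$ while $d_V(x,y)\leq\Theta$ for all domains
$V\supsetneq U$.
\end{Lem}

\begin{proof}
We build a tree of domains with root $S$. If $V$ is in the tree and
$d_V(x,y)\leq\Theta$, choose a geodesic from $\pi_V(x)$ to $\pi_V(y)$. The
children of $V$ are the domains that occur as components of $V\setminus v$, for
$v$ a vertex of this geodesic. There are at most $2\Theta+2$ of them, and they
have smaller complexity than $V$. By (P4), if $U$ is as in the statement and
$U\subsetneq V$, then $U$ lies in a child of $V$. So $U$ belongs to the tree.
\end{proof}

\begin{Lem}\label{L:middle}
Let $Y$ be a proper subsurface. Suppose that $(x|y)^U_z\leq K$ for all domains
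$U$, and that $d_Y(x,z)>2M$ and $d_Y(z,y)>2M$. Then $h_Y(z)\leq C(K)$.
\end{Lem}

\begin{proof}
By (P7) it is enough to show that $d_U(z,\partial Y)\leq K+2M$ for each domain
$U$ cut by $\partial Y$. If $Y\subsetneq U$, then by (P4) the geodesics in
$\C(U)$ from $z$ to $x$ and from $z$ to $y$ both pass within $M$ of
$\partial Y$. This gives $(x|y)^U_z\geq d_U(z,\partial Y)-2M$. Suppose instead
that $Y$ and $U$ overlap, and that $d_U(z,\partial Y)>M$. By (P3),
$d_Y(z,\partial U)\leq M$. Hence $d_Y(x,\partial U)>M$, and so
$d_U(x,\partial Y)\leq M$. The same holds for $y$, and again
$(x|y)^U_z\geq d_U(z,\partial Y)-2M$.
\end{proof}


\section{Proof of Theorem \ref{T:back}}\label{S:back}

We argue by induction on $\xi(S)$. If $\xi(S)=1$, the only domain is $S$, the
map $\pi_S$ is a quasi-isometry by (P5), and the theorem follows from the
stability of quasigeodesics. Assume from now on that $\xi(S)\geq2$ and that the
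theorem holds in smaller complexity.

Put $\Def(x,z,y)=d(z,\med(x,y,z))$. After enlarging $K_0$, (P5) and (P6) give
\begin{equation}\label{E:def}
\Def(x,z,y)\asymp\sum_Y\bigl[(x|y)^Y_z\bigr]_K\qquad(K\geq K_0)\ ,
\end{equation}
with multiplicative and additive constants $C(K)$. A Gromov product is
$1$-Lipschitz in each variable, and $[t_1+\dots+t_4]_{4K}\leq4\sum[t_i]_K$. So
(\ref{E:def}) and (P5) imply that if $x',y',z'$ are within $R$ of $x,y,z$, then
\begin{equation}\label{E:lip}
\Def(x,z,y)\leq C\bigl(\Def(x',z',y')+R+1\bigr)\ .
\end{equation}
Fix a geodesic $u$. For a compact interval $J$ in its domain, define the
{\bf defect}
$$
\delta(J)=\sup\bigl\{\Def(u(a),u(b),u(c)): a\leq b\leq c\ \text{in}\ J\bigr\}\ .
$$
It is finite by (\ref{E:lip}). We must bound it in terms of $S$ alone. All
intervals in this section are compact.

\begin{Lem}\label{L:stratum}
There is $A=A(S)\geq1$ such that $\delta(J)\leq A$ if $J$ has length at most
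one, and $\delta(J)\leq A(R+1)$ if, for some curve $\alpha$, we have
$h_\alpha\circ u\leq R$ at both endpoints of $J$.
\end{Lem}

\begin{proof}
The first statement follows from (\ref{E:lip}). For the second, $u|_J$ stays
within $R$ of a constant speed geodesic $u'$ in $D(\alpha)$. If $\alpha$ cuts
the domain $Y$, then $\pi_Y\circ u'$ is bounded by (P2). Otherwise $Y$ lies in a
component $W$ of $S\setminus\alpha$. Up to bounded error, $\pi_Y\circ u'$ is
then the projection of the $\Tbar(W)$ component of $u'$. This component is a
geodesic, so the inductive hypothesis applies to it. In both cases the Gromov
products along $u'$ are uniformly bounded. Now use (\ref{E:def}) and
(\ref{E:lip}).
\end{proof}

The next two lemmas say that progress in a curve graph brings $u$ near a
stratum, up to an error given by the defect.

\begin{Lem}\label{L:cross}
If $Y$ is a proper domain and $d_Y(u(a),u(b))\geq9M$, then
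$h_Y(u(t))\leq\delta([a,b])+C$ for some $t\in[a,b]$.
\end{Lem}

\begin{proof}
Choose $t$ with $(u(t)|u(b))^Y_{u(a)}\in[4M,5M]$, and let
$w=\med(u(a),u(t),u(b))$. By (P6), $\pi_Y(w)$ is at least $3M$ from both
$\pi_Y(u(a))$ and $\pi_Y(u(b))$, and $(u(a)|u(b))^U_w\leq M$ for all domains
$U$. Lemma \ref{L:middle} gives $h_Y(w)\leq C$. Finally,
$d(u(t),w)\leq\delta([a,b])$.
\end{proof}

\begin{Lem}\label{L:crossS}
There is $L_0=L_0(S)$ with the following property. Let $J^-,J^+$ be intervals,
and let $p^\pm,q^\pm$ be the endpoints of $u|_{J^\pm}$, in either order. Suppose
that a vertex $v\in\C(S)$ satisfies
$$
(p^\pm|q^\pm)^S_v\leq2M\ ,\qquad (p^-|p^+)^S_v\geq L_0\ ,\qquad
(q^-|q^+)^S_v\geq L_0\ .
$$
Then there are a curve $\alpha$ and times $t^\pm\in J^\pm$ with
$h_\alpha(u(t^\pm))\leq\delta(J^\pm)+C$.
\end{Lem}

\begin{proof}
Choose $t^\pm\in J^\pm$ so that $(u(t^\pm)|q^\pm)^S_{p^\pm}$ is within $M$ of
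$(v|q^\pm)^S_{p^\pm}$, and let $w^\pm=\med(p^\pm,u(t^\pm),q^\pm)$. Both
$\pi_S(w^\pm)$ and $v$ lie near a geodesic from $\pi_S(p^\pm)$ to
$\pi_S(q^\pm)$, at nearly the same distance from its start. So
$d_S(w^\pm,v)\leq C_1$ for a constant $C_1=C_1(S)$. Take $L_0>2C_1+2M$, and call
a proper domain $U$ \emph{near} if $d_S(v,\partial U)\leq2C_1+M$.

If $U$ is not near, then $d_U(w^-,w^+)\leq M$ by (P4). If $U$ is near, then
$d_U(p^-,p^+)\leq M$ and $d_U(q^-,q^+)\leq M$ by (P4), because the corresponding
geodesics in $\C(S)$ stay at least $L_0$ away from $v$.

Suppose that $d_U(p^-,q^-)\geq11M$ for some near $U$. Then Lemma \ref{L:cross}
applies to $U$ on both intervals. We take $\alpha\subset\partial U$ and use the
times given by that lemma. Otherwise, (P6) bounds $d_U(w^-,w^+)$ for all near
$U$ as well, and so $d(w^-,w^+)\leq C$ by (P5). Any $\alpha\in P(w^-)$ has
$h_\alpha(w^-)\leq C$ by (P2) and (P7), and
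$d(u(t^\pm),w^\pm)\leq\delta(J^\pm)$.
\end{proof}

We now show that a large defect reproduces itself many times.

\begin{Prop}\label{P:many}
There are $\kappa\in(0,1)$ and $\delta_1$, depending only on $S$, such that
every interval $J$ with $\delta=\delta(J)\geq\delta_1$ contains
\begin{enumerate}
\item at least $\kappa\delta$ pairwise disjoint intervals, each of defect at
least $\kappa\delta$;
\item an interval of defect at least $\kappa\delta$ on which
$h_\alpha\circ u\leq2\delta$ for some curve $\alpha$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $a\leq b\leq c$ in $J$ so that $z=u(b)$ and $w=\med(u(a),u(b),u(c))$
satisfy $d(w,z)\geq\delta/2$. Fix an integer $L\geq\max\{K_0,5M,L_0+M\}$
depending only on $S$. Write
$$
e_Y=d_Y(w,z)\ ,\qquad n_Y=\lfloor e_Y/6L\rfloor\ .
$$
By (P5) with threshold $6L$, and (P8), there is a color for which
$N=\sum n_Y$, summed over domains of that color, is at least a fixed multiple
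of $\delta$. A {\bf wall} is a pair $(Y,k)$, where $Y$ has this color and
$1\leq k\leq n_Y$. There are $N$ walls.

\smallskip\noindent\emph{Crossing a wall.}
Put $F_Y(t)=(u(t)|z)^Y_w$. Then $F_Y(b)=e_Y$, while $F_Y(a),F_Y(c)\leq M$ by
(P6). Given a wall $(Y,k)$, let $s=(6k-3)L$. There are intervals
$J^-\subset[a,b]$ and $J^+\subset[b,c]$ on which $|F_Y-s|\leq2L$, each having
one endpoint with $F_Y\leq s-L$ and the other with $F_Y\geq s+L$. To find $J^-$,
divide $[a,b]$ into steps of length at most one. Take the last division point
with $F_Y\leq s-L$ and the first later one with $F_Y\geq s+L$. The construction
of $J^+$ is symmetric. For $t\in J^\pm$ we have
\begin{equation}\label{E:inside}
d_Y(u(t),w)\geq F_Y(t)\geq L\ ,\qquad d_Y(u(t),z)\geq e_Y-F_Y(t)\geq L\ .
\end{equation}

We claim that there are a curve $\alpha$ and times $t^\pm\in J^\pm$ with
\begin{equation}\label{E:near}
h_\alpha(u(t^\pm))\leq\delta(J^\pm)+C\ .
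\end{equation}
If $Y\neq S$, this follows from Lemma \ref{L:cross}. If $Y=S$, let $v$ be the
vertex at distance $s$ from $\pi_S(w)$ on a geodesic to $\pi_S(z)$. Let $p^\pm$
be the endpoints of $u|_{J^\pm}$ with $F_S\leq s-L$, and $q^\pm$ the other
endpoints. The triangle inequality gives $(p^\pm|w)^S_v\geq L$ and
$(q^\pm|z)^S_v\geq L$. Since $(w|z)^S_v=0$, the hypotheses of Lemma
\ref{L:crossS} follow from (P1). This proves the claim.

\smallskip\noindent\emph{Comparing walls.}
Let $Y\neq Z$ be domains that carry walls. They overlap. Write $Y\prec Z$ if
$$
d_Z(w,\partial Y)\leq M\qquad\text{and}\qquad d_Y(z,\partial Z)\leq M\ .
$$
Since $e_Y,e_Z>2M$, applying (P3) to $w$ and to $z$ shows that exactly one of
$Y\prec Z$ and $Z\prec Y$ holds. Suppose that $Y\prec Z$ and that $t$ lies in an
interval $J^\pm$ of a wall $(Y,k)$. By (\ref{E:inside}),
$d_Y(u(t),\partial Z)>M$. So (P3) gives $d_Z(u(t),\partial Y)\leq M$, and
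\begin{equation}\label{E:frozen}
d_Z(u(t),w)\leq2M\ .
\end{equation}
Comparing with (\ref{E:inside}) for $Z$, we see that intervals attached to walls
in different domains are disjoint. Intervals attached to different walls in the
same domain $Y$ are also disjoint, since $F_Y$ has disjoint ranges on them.

Say that $(Y,k)$ precedes $(Z,l)$ if $Y\prec Z$, or if $Y=Z$ and $k<l$. Of any
two walls, exactly one precedes the other. So among any $m$ walls, one precedes
at least $(m-1)/2$ of the others. It follows that at least $N/2-1$ walls each
precede at least $N/4$ walls. Call these walls \emph{good}.

\smallskip\noindent\emph{The defect across a good wall.}
Let $(Y,k)$ be good, with $\alpha$ and $t^\pm$ as in (\ref{E:near}). For
$Y\prec Z$, (\ref{E:frozen}) gives
$$
(u(t^-)|u(t^+))^Z_z\geq e_Z-4M\geq Ln_Z\ .
$$
Also $(u(t^\pm)|w)^Y_z=e_Y-F_Y(t^\pm)\geq6L(n_Y-k)+L$, so by (P1),
$$
(u(t^-)|u(t^+))^Y_z\geq L(n_Y-k)\ .
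$$
The sum in (\ref{E:def}), with threshold $L$, is therefore at least $LN/4$.
Since $t^-\leq b\leq t^+$, we obtain $\delta([t^-,t^+])\geq c_1\delta$ for some
$c_1=c_1(S)>0$, provided $\delta_1$ is large. By (\ref{E:near}) and convexity,
$h_\alpha\circ u\leq2\delta$ on $[t^-,t^+]$. This proves (2). By (\ref{E:near})
and Lemma \ref{L:stratum},
$$
c_1\delta\leq\delta([t^-,t^+])\leq
A\bigl(\max\{\delta(J^-),\delta(J^+)\}+C\bigr)\ .
$$
So one of $J^\pm$ has defect at least $c_1\delta/2A$. Choosing one such interval
for each good wall proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:back}]
Let $J_0$ be an interval and $\delta=\delta(J_0)$. We reach a contradiction if
$\delta$ is sufficiently large in terms of $S$. All intervals below lie in
$J_0$.

Put $\Theta=C_2\delta$, and call a domain $Y$ {\bf active} on $J$ if
$\diam\pi_Y(u(J))>\Theta$. We choose $C_2=C_2(S)$ so large that:
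\begin{enumerate}
\item[(a)] if $h_\sigma\circ u\leq2\delta$ on $J$ and $\sigma$ cuts $Y$, then
$Y$ is not active on $J$;
\item[(b)] if $Y$ is active on $[a,b]$, then $d_Y(u(a),u(b))\geq\Theta/2$.
\end{enumerate}
Here (a) follows from (P2). For (b), note that the Gromov products of ordered
triples along $u|_{J_0}$ are at most $C\delta$, so that
$\diam\pi_Y(u([a,b]))\leq d_Y(u(a),u(b))+4C\delta$.

Let $J$ be an interval and $\F$ a set of proper domains. Call the pair $(J,\F)$
{\bf admissible} if $S$ is not active on $J$, the boundaries of the members of
$\F$ together form a multicurve, and each $Z\in\F$ is inactive on $J$ and
satisfies $h_Z\circ u\leq2\delta$ there. The members of $\F$ are then unions of
pairs of pants from a single pants decomposition, so
$|\F|\leq n_0:=2^{|\chi(S)|}$. By Proposition \ref{P:many} (2) and (a), there is
an admissible pair $(J,\emptyset)$ with $\delta(J)\geq\kappa\delta$. Put
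$$
p=\xi(S)^2+2\ ,\qquad \theta=\kappa^{p+1}/4A\ .
$$

\begin{Claim}\label{C:step}
Let $\eta>0$, and assume that $\delta$ is large in terms of $\eta$ and $S$. If
$(J,\F)$ is admissible and $\delta(J)\geq\eta\delta$, then there is an
admissible pair $(J',\F')$ with $|\F'|=|\F|+1$ and
$\delta(J')\geq\theta\eta\delta$.
\end{Claim}

\noindent Applying the claim with $\eta=\kappa\theta^j$ for $j=0,\dots,n_0$
contradicts the bound $|\F|\leq n_0$. It remains to prove the claim. Set
$\rho=2\theta\eta\delta$.

\smallskip\noindent\emph{Case 1: some proper domain $Z$ is active on an
interval $[a,b]\subset J$ on which $h_Z\circ u\geq\rho$.}
By (b), we can divide $[a,b]$ into three consecutive intervals, the endpoints of
each being at least $9M$ apart in $\C(Z)$, so that the middle interval $J'$ has
$\diam\pi_Z(u(J'))\leq22M$. Thus $Z$ is not active on $J'$. Lemma
\ref{L:cross} on the two outer intervals, together with convexity, gives
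$h_Z\circ u\leq2\delta$ on $J'$. The same lemma on $J'$ gives
$\delta(J')\geq\rho-C\geq\theta\eta\delta$. Since $Z$ is active on $J$, it does
not belong to $\F$, and by (a) it is not cut by the boundary of any member of
$\F$. So $(J',\F\cup\{Z\})$ is admissible.

\smallskip\noindent\emph{Case 2: there is no such domain.}
We show that this is impossible. For a proper domain $Z$, the set
$I_Z=\{t\in J:h_Z(u(t))\leq\rho\}$ is an interval or is empty. We first cut $J$
into at most $\delta^p$ pieces, each of which has length at most one or lies in
some $I_Z$.

Suppose that $J_1\subset J$ is a piece on which no domain of complexity greater
than $k$ is active. At the start, $J_1=J$ and $k=\xi(S)-1$. By (b) and Lemma
\ref{L:count}, at most $(2\Theta+3)^{\xi(S)}$ domains $Z$ of complexity $k$ are
active on $J_1$. Cut $J_1$ at the endpoints of the corresponding intervals
$I_Z$, and set aside the pieces that lie in one of them. On each remaining
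piece, $h_Z\circ u\geq\rho$ for all these $Z$. By the assumption of Case 2, no
domain of complexity greater than $k-1$ is active on such a piece, and we
continue with $k-1$ in place of $k$.

After $\xi(S)-1$ rounds, no domain is active on any remaining piece. By Lemma
\ref{L:count} and (P5), such a piece has length at most
$C\Theta(2\Theta+3)^{\xi(S)}$, and we cut it into pieces of length at most one.
The total number of pieces is at most $C\delta^{\xi(S)^2+1}\leq\delta^p$. By
Lemma \ref{L:stratum}, each piece has defect at most
$$
A(\rho+1)=\tfrac12\kappa^{p+1}\eta\delta+A<\kappa^{p+1}\eta\delta\ .
$$

On the other hand, apply Proposition \ref{P:many} (1) to $J$, then to each of
the resulting intervals, and so on, $p+1$ times in all. This produces at least
$(\kappa^{p+1}\eta\delta)^{p+1}$ disjoint intervals in $J$, each of defect at
least $\kappa^{p+1}\eta\delta$. For large $\delta$ their number exceeds
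$\delta^p$, so one of them contains no cut point and lies in a single piece.
This contradiction proves the claim.

Thus the defect is bounded in terms of $S$, and (\ref{E:def}) bounds the Gromov
products.
\end{proof}


\section{Proof of Theorems \ref{T:short} and \ref{T:rays}}\label{S:short}

Fix $\varepsilon>0$, a proper subsurface $Y$, and a component $\alpha$ of
$\partial Y$. Write $\diam_Yu$ for the diameter of $\pi_Y\circ u$, and let
$\Lambda=\Lambda(\varepsilon)$ be as in (\ref{E:crossing}). It is enough to
consider compact geodesic segments. Every curve that crosses $\alpha$ cuts $Y$.
So by Proposition \ref{P:wolpert}, (\ref{E:crossing}) and (P2), there is
$\eta=\eta(\varepsilon)>0$ such that for $x,x'\in\T$ with $d(x,x')\leq\eta$,
\begin{equation}\label{E:eta}
\ell_\alpha(x)\leq\varepsilon\Longrightarrow\ell_\alpha(x')\leq2\varepsilon\ ,
\qquad
\ell_\alpha(x)\geq\varepsilon\Longrightarrow d_Y(x,x')\leq C(\varepsilon)\ .
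\end{equation}
We treat in turn geodesics on which $\alpha$ has bounded length, geodesics at
bounded distance from $D(\alpha)$, and arbitrary geodesics.

\begin{Lem}\label{L:band}
If $\varepsilon\leq\ell_\alpha\leq2\varepsilon$ along $u$, then
$\diam_Yu\leq C(\varepsilon)$.
\end{Lem}

\begin{proof}
Let $\ell=\ell_\alpha\circ u$. Dividing $u$ at the minimum of $\ell$ and
reversing one part, we may assume that $\ell$ is nonincreasing on $[0,T]$. Then
\begin{equation}\label{E:moment}
\int_0^Tt\,\ell''(t)\,dt=T\ell'(T)-\ell(T)+\ell(0)\leq2\varepsilon\ .
\end{equation}
Put $t_0=0$. Given $t_j$, choose a curve $\beta_j$ crossing $\alpha$ with length
at most $\Lambda$ at $u(t_j)$. Let $t_{j+1}$ be the first later time at which
its length is $2\Lambda$; if there is none, stop. By (P2), the projection to
$\C(Y)$ has diameter at most $C(\varepsilon)$ on each $[t_j,t_{j+1}]$ and on the
final interval. So we need only bound the number of steps.

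Let $f=\ell_{\beta_j}\circ u$, and let $s$ be the last time in $[t_j,t_{j+1}]$
with $f(s)=\Lambda$. For $s\leq t\leq t_{j+1}$, convexity gives $f'(t)\geq0$ and
$tf'(t)\geq(t-s)f'(t)\geq f(t)-\Lambda$. By Lemma \ref{L:hessian},
$$
C(\varepsilon)\int_s^{t_{j+1}}t\,\ell''\,dt\geq\int_s^{t_{j+1}}t\,(f')^2\,dt
\geq\int_s^{t_{j+1}}(f-\Lambda)f'\,dt=\frac{\Lambda^2}{2}\ .
$$
Since $\ell''\geq0$, (\ref{E:moment}) bounds the number of steps.
\end{proof}

\begin{Lem}\label{L:tube}
If $\ell_\alpha\geq\varepsilon$ and $h_\alpha\leq R$ along $u$, then
$\diam_Yu\leq C(\varepsilon,R)$.
\end{Lem}

\begin{proof}
Within distance $R+1$ of each endpoint of $u$, choose a point of $\T$ with
$\ell_\alpha\leq\varepsilon$. Join these points to the endpoints of $u$ by
geodesics, and divide each of the two geodesics into
$m=\lceil(R+1)/\eta\rceil$ equal parts. Connecting corresponding division points
gives constant speed geodesics $u_0,\dots,u_m:[0,1]\to\T$, with $u_m$ a
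reparametrization of $u$. By convexity, $\ell_\alpha\leq\varepsilon$ along $u_0$,
and $d(u_k(t),u_{k+1}(t))\leq\eta$ for all $t$.

Let $E_k$ be the supremum of $\diam_Y(u_k|_J)$ over intervals $J$ on which
$\ell_\alpha\circ u_k\geq\varepsilon$, or zero if there are none. Lemma
\ref{L:band} gives $E_0\leq C(\varepsilon)$. Suppose that
$\ell_\alpha\circ u_{k+1}\geq\varepsilon$ on $J$. Since $\ell_\alpha\circ u_k$
is convex, $J$ is the union of at most two intervals on which
$\ell_\alpha\circ u_k\geq\varepsilon$ and at most one on which
$\ell_\alpha\circ u_k\leq\varepsilon$. On an interval of the first kind,
(\ref{E:eta}) bounds the diameter of $\pi_Y\circ u_{k+1}$ by
$E_k+C(\varepsilon)$. On one of the second kind, (\ref{E:eta}) allows us to apply
Lemma \ref{L:band} to $u_{k+1}$. Hence $E_{k+1}\leq2E_k+C(\varepsilon)$, and
$E_m\leq C(\varepsilon,R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:short}]
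By Theorem \ref{T:back} and Lemma \ref{L:middle}, there is $R=R(S)$ such that,
for any geodesic $u$ in $\T$ and $a\leq t\leq b$,
\begin{equation}\label{E:R}
d_Y(u(a),u(t))>2M\ \text{ and }\ d_Y(u(t),u(b))>2M
\quad\Longrightarrow\quad h_Y(u(t))<R\ .
\end{equation}
Suppose now that $\ell_\alpha\geq\varepsilon$ along $u$. By (\ref{E:eta}),
$\pi_Y\circ u$ moves by at most $C(\varepsilon)$ in time $\eta$. So if
$d_Y(u(a),u(b))>4M+C(\varepsilon)$, some $t\in[a,b]$ satisfies the hypothesis of
(\ref{E:R}). Since $h_\alpha\leq h_Y$, the projection has bounded diameter on
every interval where $h_\alpha\circ u\geq R$. By convexity, the domain of $u$ is
the union of at most two such intervals and at most one on which
$h_\alpha\circ u\leq R$. Lemma \ref{L:tube} applies to the latter.
\end{proof}

For Theorem \ref{T:rays} we need a version of a known property of hierarchy
paths (cf.\ \cite{DHS}).

\begin{Lem}\label{L:unbounded}
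Every infinite geodesic ray $r$ has unbounded projection to the curve graph of
some domain.
\end{Lem}

\begin{proof}
Suppose not. Let $\U$ be the set of domains $U$ with $d_U(r(0),r(t))>M$ for all
large $t$. By Theorem \ref{T:back}, any other domain has
$d_U(r(0),r(t))\leq M+2B$ for all $t$. Since $r$ is unbounded, (P5) shows that
$\U$ is infinite. Let $V$ have least complexity among the domains that contain
infinitely many members of $\U$. Let $U_1,U_2,\dots$ be distinct members
properly contained in $V$, and let $N$ be a bound for $d_V(r(0),r(t))$.

For each $k$, (P4) provides curves $v^k_0,\dots,v^k_N\in\C(V)$ and indices
$j(i,k)$, for $i\leq k$, such that $v^k_{j(i,k)}$ does not cut $U_i$. Pass to a
subsequence in $k$ along which each $j(i,k)$ is eventually constant, and then
keep an infinite set of $i$ for which this constant is the same. Now any
finitely many of the $U_i$ are missed by a common curve of $\C(V)$. The possibly
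disconnected subsurfaces filled by the first $m$ of the $U_i$ increase with $m$,
so they stabilize. Hence one curve $v\in\C(V)$ misses all the $U_i$. A component
of $V\setminus v$ contains infinitely many of them, contrary to the choice of
$V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rays}]
Let $Y$ be a domain given by Lemma \ref{L:unbounded}. If $Y\neq S$ and
$\alpha\subset\partial Y$, then Theorem \ref{T:short} shows that $\ell_\alpha$
has infimum zero on every tail of $r$. By convexity it tends to zero. If $Y=S$,
then for $s\leq t$, Theorem \ref{T:back} gives
$$
d_S(r(0),r(t))\geq(r(s)|r(t))^S_{r(0)}\geq d_S(r(0),r(s))-B\ .
$$
So these quantities tend to infinity with $s$, and the shadow converges to a
point of $\partial\C(S)=\EL$.
\end{proof}


\section{Proof of Theorem \ref{T:main}}\label{S:main}

Fix a base point $o\in\T$. The existence statement follows from the next
proposition.

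\begin{Prop}\label{P:limit}
Let $x_n^\pm\in\T$ be sequences such that $\pi_S(x_n^\pm)$ converge to distinct
points $\nu^\pm\in\EL$. After translating parameters and passing to a
subsequence, the geodesics $u_n$ from $x_n^-$ to $x_n^+$ converge, uniformly on
compact sets, to a geodesic $u:\R\to\T$ joining $\nu^-$ to $\nu^+$.
\end{Prop}

\begin{proof}
Constants in this proof may depend on the two sequences.

\begin{Claim}\label{C:bounds}
For each $r>0$ there is $K_r$ such that the following holds for large $n$. If
$z$ lies on $u_n$ and $d_S(o,z)\leq r$, then $d_Y(o,z)\leq K_r$ for all domains
$Y$, and $d_\alpha(o,z)\leq K_r+K(\varepsilon)$ whenever
$\ell_\alpha(z)\geq\varepsilon$.
\end{Claim}

\noindent Let $Y$ be a proper subsurface. If $d_S(o,\partial Y)>r+M$, then
$d_Y(o,z)\leq M$ by (P4). Suppose that $d_S(o,\partial Y)\leq r+M$. Choose $N$,
depending on $r$, so that $(x_n^\pm|x_N^\pm)^S_o>r+2M$ for $n\geq N$. Then
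$d_Y(x_n^\pm,x_N^\pm)\leq M$ by (P4). By (P9), $d_Y(o,x_n^\pm)$ is therefore
bounded independently of $Y$ and of $n\geq N$. If $Y$ is a domain, Theorem
\ref{T:back} now bounds $d_Y(o,z)$. If $Y$ is an annulus with core $\alpha$ and
$\ell_\alpha(z)\geq\varepsilon$, then by convexity $\ell_\alpha\geq\varepsilon$
on one of the two parts into which $z$ divides $u_n$. Theorem \ref{T:short}
gives $d_\alpha(z,x_n^\pm)\leq K(\varepsilon)$ for one of the signs. The claim
follows.

Since $\nu^-\neq\nu^+$, the products $(x_n^-|x_n^+)^S_o$ are bounded.
Parametrize $u_n$ so that $d_S(x_n^-,u_n(0))$ is within $M$ of
$(o|x_n^+)^S_{x_n^-}$. By Theorem \ref{T:back} and hyperbolicity,
$d_S(o,u_n(0))$ is bounded. For each fixed $t$, the points $z_n=u_n(t)$ are then
defined for large $n$, and $d_S(o,z_n)$ is bounded.

We show that $z_n$ has a convergent subsequence in $\Tbar$. By the collar lemma,
a curve crossed by $P(z_n)$ has length bounded below. So Claim \ref{C:bounds}
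and (P2) bound $d_Y(o,P(z_n))$, uniformly over all subsurfaces $Y$ cut by
$P(z_n)$. By (P9), we may pass to a subsequence on which $P(z_n)=P$ is constant
and the lengths of its curves converge. Suppose that $\alpha\in P$ has positive
limiting length. Then $d_\alpha(o,z_n)$ is bounded, by Claim \ref{C:bounds}. The
description of a short curve crossing $\alpha$ given after (\ref{E:crossing})
shows that the twist coordinate of $z_n$ about $\alpha$ is bounded. Twists about
the other curves of $P$ do not affect convergence, by Proposition
\ref{P:completion} (1). So a subsequence converges.

A diagonal argument over rational $t$ now gives a subsequence of the $u_n$
converging to a geodesic $u:\R\to\Tbar$. If $d_S(o,u(t))\leq r$, then Claim
\ref{C:bounds} and (P5) bound $d(o,u_n(t))$ for large $n$, and hence bound
$|t|$, in terms of $r$. Thus $d_S(o,u(t))\to\infty$ as $|t|\to\infty$. For
$t>0$, Theorem \ref{T:back} gives
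$$
(u_n(t)|x_n^+)^S_{u_n(0)}\geq d_S(u_n(0),u_n(t))-B\ .
$$
Hence $\liminf_n(u(t)|x_n^+)^S_o\geq d_S(o,u(t))-C$, and the shadow of $u$
converges to $\nu^+$ as $t\to\infty$. The same argument applies to $\nu^-$.

Finally, by Proposition \ref{P:completion} (3), the same curves have length zero
at all points of $u$. Since the shadow is unbounded, there are no such curves,
and $u$ lies in $\T$.
\end{proof}

Two rays are {\bf asymptotic} if they stay a bounded distance apart.

\begin{Cor}\label{C:visibility}
Let $r^-,r^+$ be rays in $\T$ whose shadows converge to distinct points of
$\EL$. There is a unique complete geodesic in $\T$ whose backward and forward
halves are asymptotic to $r^-$ and $r^+$.
\end{Cor}

\begin{proof}
Apply Proposition \ref{P:limit} with $x_n^\pm=r^\pm(n)$. The points $u_n(0)$ are
bounded, so by convexity the two halves of $u_n$ stay within a fixed distance of
$r^-$ and $r^+$. The same is true of the limit. Uniqueness holds because
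complete geodesics in $\T$ at bounded distance coincide.
\end{proof}

Uniqueness in Theorem \ref{T:main} thus comes down to whether a lamination
determines a ray up to asymptotic equivalence. The next two propositions
complete the proof of the theorem.

\begin{Prop}\label{P:unique}
Let $r,r'$ be rays in $\T$ whose shadows converge to the same point of $\EL$.
For a proper domain $Y$, put $e_Y=\limsup_{t\to\infty}d_Y(r(0),r(t))$. If
$\sup_Ye_Y<\infty$, or if $\xi(S)\leq3$, then $r$ and $r'$ are asymptotic.
\end{Prop}

\begin{proof}
Replacing $r'$ by an asymptotic ray, we may assume that $r(0)=r'(0)=o$. By
convexity, it suffices to find points $z$ on $r$, arbitrarily far from $o$, and
points $z'$ on $r'$, with $d(z,z')$ bounded. For each proper domain $Y$, (P4)
shows that any two points sufficiently far out on the rays have projections to
$\C(Y)$ within $M$ of each other. So $e_Y$ is finite, and all such points $y$
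satisfy $d_Y(o,y)\geq e_Y-M$. By Theorem \ref{T:back}, every point $z$ of either
ray satisfies
\begin{equation}\label{E:eY}
d_Y(o,z)\leq e_Y+M+2B\ .
\end{equation}

Suppose first that $\sup e_Y<\infty$. For large $k$, choose $z$ and $z'$ with
$d_S(o,z)$ and $d_S(o,z')$ in $[k,k+M]$. Theorem \ref{T:back} and (P1) give
$(z|z')^S_o\geq k-B-2M$, so $d_S(z,z')\leq C$. Now (\ref{E:eY}) and (P5) bound
$d(z,z')$ independently of $k$.

Suppose next that $\xi(S)\leq3$ and $\sup e_Y=\infty$. Let $j$ be the least
complexity for which the numbers $e_Y$ are unbounded. Put
$K=\max\{3M,K_0+2B\}$, and call $Y$ \emph{large} if $e_Y\geq K+5M$. There are
infinitely many large domains $Y$ of complexity $j$; fix one. Since
$\xi(S)\leq3$, at most one domain $Z$ is disjoint from $Y$, and if it exists
then $\partial Z=\partial Y$. The domains not cut by $\partial Y$ are $Y$, $Z$,
and the proper subdomains of $Y$. For the last kind, $e_U$ is bounded
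independently of $Y$.

Choose $z$ on $r$ so that the maximum of $d_U(o,z)$, over the large domains
$U\in\{Y,Z\}$, lies in $[K,K+M]$. Choose $z'$ on $r'$ in the same way. By
(\ref{E:R}), applied to the domain that attains the maximum, $h_Y(z)<R$ and
$h_Y(z')<R$. So $d_U(z,z')$ is bounded when $\partial Y$ cuts $U$. For the other
domains it is bounded by the choice of $z,z'$ and by (\ref{E:eY}). Thus $d(z,z')$
is bounded independently of $Y$. Finally, if $d_U(o,r(t))\geq K$ for some
$t\leq T$, then $d_U(o,r(T))\geq K_0$ by Theorem \ref{T:back}. For fixed $T$
this holds for only finitely many $U$. So the points $z$ are unbounded as $Y$
varies.
\end{proof}

The construction below passes through an infinite chain of flats. It is modelled
on the CAT(0) spaces studied by Croke and Kleiner \cite{CK}.

\begin{Prop}\label{P:nonunique}
If $\xi(S)\geq4$, there are two distinct rays from $o$ whose shadows converge to
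the same point $\nu\in\EL$. Consequently, every other point of $\EL$ is joined to
$\nu$ by at least two geodesics.
\end{Prop}

\begin{proof}
Choose disjoint domains $Y_0,Y_1$ of complexity one, each bounded by a single
separating curve. Each can be taken to be a one-holed torus or a disk with three
punctures. Their boundaries are distinct, since $\xi(S)>3$. We will construct
domains $Y_i$ of the same kind, with $Y_{i+1}$ disjoint from $Y_i$. Each will
come with a pseudo-Anosov $\varphi_i$ of $Y_i$, extended by the identity, and
with its axis $a_i$ in $\T(Y_i)$ \cite{DW}, oriented in the direction of
translation. The choices of $\varphi_0,\varphi_1$ are arbitrary. The complement
$W_i$ of $Y_i$ is a domain of complexity at least two, and
$D(\partial Y_i)=\Tbar(Y_i)\times\Tbar(W_i)$.

For $\theta\in\{\pi/6,\pi/3\}$, put $s_i=\cos\theta$ for $i$ even and
$s_i=\sin\theta$ for $i$ odd. In the product
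$D(\partial Y_{i-1}\cup\partial Y_i)$, consider a ray which moves along $a_{i-1}$
and $a_i$ with speeds $s_{i-1}$ and $s_i$, and is constant in the remaining
factor. Let $r_i^\theta$ be the ray from $o$ asymptotic to it. The two rays
$r_1^\theta$ are distinct. Let $\varepsilon_0$ be the smaller of $1$ and a
quarter of the distance between the two points $r_1^\theta(1)$.

Suppose that the construction has reached $Y_i$. The ray $r_i^\theta$ has
unbounded projection to $\C(Y_i)$. So by (\ref{E:R}) there is a time
$t_i^\theta\geq i$ with
\begin{equation}\label{E:visit}
d_{Y_i}(o,r_i^\theta(t_i^\theta))\geq i+2M\ ,\qquad
h_{Y_i}(r_i^\theta(t_i^\theta))<R\ .
\end{equation}
Write $Z=Y_{i-1}$ and $\varphi=\varphi_{i-1}$. Let $Z'$ be the image of $Z$ under
a mapping class of $W_i$, chosen so that $d_{W_i}(\partial Z,\partial Z')\geq3$.
Choose a pseudo-Anosov $\varphi'$ of $Z'$. We will take
$$
Y_{i+1}=\varphi^nZ'\ ,\qquad\varphi_{i+1}=\varphi^n\varphi'\varphi^{-n}
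$$
for a large integer $n$.

\begin{Claim}\label{C:converge}
As $n\to\infty$, the resulting rays $r_{i+1}^\theta$ converge to $r_i^\theta$
uniformly on compact sets.
\end{Claim}

\noindent We work first in $\Tbar(W_i)$, and allow constants to depend on
everything except $n$ and the parameter $s$ below. Let $b$ and $b'$ be axes of
$\varphi$ and $\varphi'$ lying in the strata of $\partial Z$ and $\partial Z'$.
Put $p=b(0)$, so that $\varphi^np=b(n\lambda)$ for some $\lambda>0$. The line $b$
has uniformly bounded projection to every domain other than $Z$. Indeed, such a
domain is either cut by $\partial Z$ or lies in the complement of $Z$, where $b$
is constant. The same holds for $b'$ and $Z'$.

Consider the geodesic from $\varphi^{-n}p$ to $b'(s)$. By Theorem \ref{T:back},
its projection to any domain other than $Z$ and $Z'$ stays near that of $p$.
Since $Z$ and $Z'$ overlap, (P3) shows that each of its points $y$ satisfies
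$d_{Z'}(y,p)\leq C$ or $d_Z(y,p)\leq C$. The first alternative holds at the
initial point and the second at the final point. So both hold, with $C+M$ in
place of $C$, at some point. By (P5), the geodesic passes within a bounded
distance of $p$.

Apply $\varphi^n$ and let $s\to\infty$. We find that the ray $b_n$ from $p$
asymptotic to $\varphi^nb'$ passes within a bounded distance of $b(n\lambda)$.
By convexity, $b_n\to b|_{[0,\infty)}$ uniformly on compact sets. Since
$s_{i+1}=s_{i-1}$, the rays $t\mapsto(a_i(s_it),b_n(s_{i+1}t))$ in
$D(\partial Y_i)$ converge to $t\mapsto(a_i(s_it),b(s_{i-1}t))$. These rays are
asymptotic to $r_{i+1}^\theta$ and $r_i^\theta$, respectively. The claim follows,
because the cone topology on the boundary of a complete CAT(0) space does not
depend on the base point \cite[II.8]{BH}.

Choose $n$ so large that, for both values of $\theta$,
$$
d(r_{i+1}^\theta(t),r_i^\theta(t))\leq2^{-i}\varepsilon_0
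\qquad\text{for}\quad t\leq\max_{1\leq j\leq i}t_j^\theta\ .
$$
This completes the inductive step. The rays $r_i^\theta$ converge to rays
$r^\theta$ from $o$, which lie in $\T$. The two limits are distinct, by the
choice of $\varepsilon_0$. By (\ref{E:visit}),
\begin{equation}\label{E:visit2}
d_{Y_i}(o,r^\theta(t_i^\theta))\geq i\ ,\qquad
h_{Y_i}(r^\theta(t_i^\theta))\leq R+1\qquad\text{for all }i\geq1\ .
\end{equation}

Every curve cuts $W_i$ or $W_{i+1}$. A curve that cuts $W_i$ must cut $Y_{i-1}$
or $Y_{i+1}$, because their boundaries are at least $3$ apart in $\C(W_i)$. So
every curve cuts infinitely many of the $Y_i$. By (P2) and the first inequality
in (\ref{E:visit2}), no curve has bounded length along $r^\theta$. By Theorem
\ref{T:rays}, the shadows of both rays converge to points of $\EL$. By the
second inequality, at the times $t_i^\theta\to\infty$ both shadows are within a
bounded distance of $\partial Y_i$. So they have the same limit $\nu$.

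Any other point of $\EL$ is the limit of the shadow of a ray $r^-$, by
Proposition \ref{P:limit}. Corollary \ref{C:visibility} joins $r^-$ to each of
the rays $r^\theta$. Distinct rays from $o$ are not asymptotic, so the two
geodesics are different.
\end{proof}


\section{Further Results}\label{S:further}

We first check that Theorem \ref{T:main} contains the theorem of Daskalopoulos
and Wentworth. The existence of axes was used above only in Proposition
\ref{P:nonunique}, which is not needed here.

\begin{Cor}\label{C:axis}
The two laminations fixed by a pseudo-Anosov $\gamma$ are joined by a unique
geodesic, and $\gamma$ translates along it.
\end{Cor}

\begin{proof}
The points $\pi_S(\gamma^no)$ converge to the two laminations as
$n\to\pm\infty$ \cite{MM1}. It is well known that $d_Y(o,\gamma^no)$ is bounded
independently of $n$ and of the proper domain $Y$ (cf.\ \cite[\S2.5]{MiMo}). By
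(P4), both halves of any geodesic joining the two laminations therefore satisfy
$\sup_Ye_Y<\infty$. Proposition \ref{P:unique} shows that there is only one such
geodesic. It is then preserved by $\gamma$, which fixes its ends and fixes no
point of $\T$. So $\gamma$ acts on it by a nontrivial translation.
\end{proof}

We end with the conjecture of \cite{BMM1} in its original form.

\begin{Cor}\label{C:kleinian}
For each $\varepsilon>0$ there is $\varepsilon'>0$, depending only on
$\varepsilon$ and $S$, with the following property. Let $u$ join $\nu^-$ to
$\nu^+$, and let $N\cong S\times\R$ be the doubly degenerate hyperbolic manifold
with these ending laminations. Every curve $\alpha$ of length less than
$\varepsilon'$ in $N$ satisfies $\inf_t\ell_\alpha(u(t))<\varepsilon$.
\end{Cor}

\begin{proof}
By \cite{Mi,BCM}, for each $K$ there is $\varepsilon'$ such that a curve $\alpha$
of length less than $\varepsilon'$ in $N$ lies in $\partial Y$ for some
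subsurface $Y$, possibly an annulus, with $d_Y(\nu^-,\nu^+)>K$. By \cite{Kl},
every Hausdorff limit of the curves of $P(u(t))$, as $t\to\pm\infty$, contains
$\nu^\pm$. So $d_Y(u(t),\nu^\pm)\leq C$ when $\pm t$ is large. Take
$K=K(\varepsilon)+2C$ and apply Theorem \ref{T:short}.
\end{proof}

\noindent In particular, a curve in the fiber that is short in the mapping torus
of a pseudo-Anosov becomes short along its Weil-Petersson axis, with constants
that do not depend on the mapping class.


\end{document}
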